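\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\de}{\partial}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Totally real submanifolds and equilibrium measures]{Optimal regularity of complex Monge-Amp\`ere equations along totally real submanifolds and of real equilibrium measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

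\begin{abstract}
We prove that the solution $u$ of the homogeneous complex Monge-Amp\`ere equation in a tube around a compact totally real submanifold of maximal dimension is $C^{1,1}$ away from the submanifold. This answers a question of Guan-Li. In fact $u^2$ is $C^{1,1}$ on the closed tube, which is optimal. We also prove an estimate of the same type for the extremal function of an arbitrary admissible $C^{2,\alpha}$ external field on $\R^n$. As an application, the weighted equilibrium measure has a continuous density $\psi$, and $\psi^{2/n}$ is Lipschitz. The exponent is sharp.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact $C^3$ totally real submanifold of real dimension $n\geq2$ in a complex manifold of complex dimension $n$. Let $\chi$ be a smooth real $(1,1)$ form, and write $\chi_u=\chi+\ddbar u$. Near $X$ we fix a strictly plurisubharmonic $C^3$ function $\rho\geq0$ which vanishes exactly on $X$ and is smooth off $X$. Such functions always exist; for smooth $X$ one can take the squared distance. On the tube $M=\{\rho<\ve^2\}$ we study the problem
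\begin{equation}\label{HCMA}
\chi_u\geq0 \text{ in } M,\quad \chi_u^n=0 \text{ in } M\setminus X,\quad u=0 \text{ on } X,\quad u=1 \text{ on } \de M.
\end{equation}
By its solution we mean the envelope
\begin{equation}\label{envelope}
u=\sup\{w\in\mathrm{USC}(\ov M)\cap\mathrm{PSH}(M,\chi)\ |\ w\leq0 \text{ on } X,\ w\leq1 \text{ on }\de M\}.
\end{equation}

For real analytic $X$ and $\chi=0$, Guillemin-Stenzel \cite{GS} and Lempert-Sz\H{o}ke \cite{LS} constructed neighbourhoods of $X$ carrying a solution whose square is analytic. These are the Grauert tubes. Their construction uses analytic continuation and does not prescribe the boundary. Guan-Li \cite[Theorem 1.2]{GL} removed the analyticity and obtained a Lipschitz solution of (\ref{HCMA}) in a small tube. They raised the problem of proving that $u\in C^{1,1}(\ov M\setminus X)$, and announced a treatment in a sequel. To our knowledge no proof has appeared.

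Real Hessian estimates are known for geodesics of K\"ahler metrics \cite{CTW} and for envelopes of $C^{1,1}$ obstacles \cite{To,CZ}. They do not apply to (\ref{HCMA}), because $u$ has a corner along $X$. We prove the following estimate, in which $d$ is the distance to $X$.

\begin{theorem}\label{tube}
There is $\ve_0>0$ such that for $0<\ve\leq\ve_0$ the envelope $u$ solves (\ref{HCMA}), belongs to $C^{0,1}(\ov M)\cap C^{1,1}_{\rm loc}(\ov M\setminus X)$, and satisfies
\begin{equation*}
|\nabla u|+d\,|\nabla^2u|\leq C
\end{equation*}
almost everywhere. Moreover, $u^2\in C^{1,1}(\ov M)$.
\end{theorem}

This cannot be improved. Take $X=\R^n/\mathbb{Z}^n\subset\C^n/\mathbb{Z}^n$, $\chi=0$ and $\rho=|y|^2+y_1^4$, where $y=\Ima z$. By the three lines theorem, $u$ is the gauge function of the convex set $\{y\ |\ \rho<\ve^2\}$, which is not an ellipsoid. So $\sup_{\{d=r\}}|\nabla^2u|$ is of order $1/r$, and $u^2$ is not $C^2$.

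The same corner appears in a basic problem of multivariate approximation. Now let $n\geq1$, and let $Q$ be a continuous function on $\R^n$ with $Q(x)-\log|x|\to\infty$ as $|x|\to\infty$. Denote by $\mathcal{L}$ the set of plurisubharmonic functions on $\C^n$ bounded above by $\log^+|z|$ plus a constant. The extremal function, the contact set and the equilibrium measure of the external field $Q$ are
\begin{gather*}
V=\sup\{w\in\mathcal{L}\ |\ w\leq Q\text{ on }\R^n\},\\
\Lambda=\{x\in\R^n\ |\ V(x)=Q(x)\},\qquad \mu_Q=\Big(\frac1\pi\ddbar V\Big)^n .
\end{gather*}
The measure $\mu_Q$ is the limit distribution of weighted Fekete points \cite{BBW}.

When $n=1$, it is the limiting eigenvalue distribution of unitary invariant random matrices. For analytic $Q$, Deift-Kriecherbauer-McLaughlin \cite{DKM} showed that its density is the square root of the positive part of an analytic function. In this dimension $V$ solves a thin obstacle problem for the Laplacian, whose optimal regularity is $C^{1,1/2}$ \cite{AC}.

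Much less is known when $n\geq2$. Berman \cite{Be09} proved $C^{1,1}$ regularity for fields defined on all of $\C^n$. For real sets, there are Lipschitz estimates for extremal functions \cite{SZ} (see also \cite{MV}) and two-sided bounds for unweighted equilibrium densities \cite{BT86,BO}. Formulas for the density are known for convex bodies \cite{BT86,Ba,BLMR} and for special weights \cite{BLMP}. As far as we know, continuity of the density was not known for a general smooth field. We obtain the optimal regularity, with no convexity assumption. Write $z=x+\sqrt{-1}y$.

\begin{theorem}\label{potential}
Suppose that $Q\in C^{2,\alpha}_{\rm loc}(\R^n)$ for some $\alpha\in(0,1)$. Then $V$ is locally Lipschitz on $\C^n$ and locally $C^{1,1}$ on $\C^n\setminus\Lambda$, with $|D^2V|\leq C/\dist(z,\Lambda)$ on bounded sets. Moreover, $\nabla_xV$ exists everywhere and belongs to $C^{0,1/2}_{\rm loc}(\C^n)$. In particular, $V|_{\R^n}\in C^{1,1/2}_{\rm loc}(\R^n)$.
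\end{theorem}

\begin{theorem}\label{density}
Under the same assumption, there is a function $H(x,p)$ on $\R^n\times\R^n$, uniformly Lipschitz in $x$, such that $H(x,p)-|p|^2$ is even and convex in $p$ and
\begin{equation}\label{Weyl}
\mu_Q=\psi\,dx,\qquad \psi(x)=\frac{n!}{(2\pi)^n}\operatorname{Vol}\{p\in\R^n\ |\ H(x,p)\leq0\}.
\end{equation}
The function $\psi^{2/n}$ is Lipschitz on $\R^n$.
\end{theorem}

Thus $\psi\leq C\dist(\cdot,\{\psi=0\})^{n/2}$, and $\psi$ itself is Lipschitz when $n\geq2$. The field $Q=|x|^2$ shows that the exponents $1/2$ and $2/n$ are sharp (Section \ref{Gauss}).

\bigskip

Let us describe the proofs. Both rest on an upper bound for the real Hessian of the form
\begin{equation}\label{shape}
\nabla^2u(v,v)\leq C\Big(|v|^2+\frac{|v^\perp|^2}{\tau}\Big),
\end{equation}
where $v^\perp$ is the part of $v$ normal to the real submanifold.

For Theorem \ref{tube}, $\tau$ is a plurisubharmonic function comparable to $d$. We approximate $u$ by the penalization of Berman \cite{Be19}. Following Chu-Tosatti-Weinkove \cite{CTW}, we apply the maximum principle to a largest eigenvalue of the real Hessian, helped by a gradient term. Here the eigenvalue is taken with respect to the right hand side of (\ref{shape}), a singular metric which is not Hermitian. Since $X$ is totally real, any vector extends to a holomorphic vector field along which $v^\perp/\tau$ is stationary, and this removes all the singular terms. Variations by holomorphic maps go back to Bedford-Taylor \cite{BT76}. Barriers of this shape on the tangent bundle were used near a boundary hypersurface by Krylov \cite{Kr}.

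For Theorems \ref{potential} and \ref{density}, we lift the problem to $\C^{n+1}$, as in Bloom \cite{Bl09}, and represent $V(z)$ by a Jensen measure. Then $\tau$ is determined by the extra coordinate. We deform the measure by polynomial shears, modelled on the extremal ellipses of real convex bodies (see \cite{BLMR}). The main point is that the same $\tau$ also bounds the tangential derivative of $V-Q$. The two bounds together produce the exponent $1/2$.

\section{Basic results and notation}
Sections 2--5 concern Theorem \ref{tube}. By mollifying $\rho$, we choose a smooth K\"ahler form $\omega\leq\ddbar\rho$ near $X$, with metric $g$ and Levi-Civita connection $\nabla$. Ordinary derivatives in holomorphic charts with uniform bounds are denoted by $D$. Real tangent vectors are identified with elements of $\C^n$.

We extend the conormal bundle of $X$ to a $C^2$ subbundle of rank $n$ of the real cotangent bundle near $X$. If $\theta^1,\dots,\theta^n$ is a local orthonormal frame for it, we put
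\begin{equation*}
N(v)=\sum_j\theta^j(v)^2 .
\end{equation*}
Near $X$, the kernel of $\theta=(\theta^1,\dots,\theta^n)$ contains no complex line.

Constants $C$ depend only on these data and on $\chi$, while $C_\ve$ may also depend on $\ve$. Neither depends on the parameters $\delta,\beta$ below. We will fix a large constant $K$, and then take $\ve$ so small that $\ve\leq\frac12$, $K\ve\leq1$ and $\chi+\ve^{-2}\ddbar\rho\geq2\omega$. For $0\leq\delta\leq1$ let $s=\sqrt{\rho+\delta^2}$.

\begin{lemma}\label{geometry}
Near $X$ we have $C^{-1}d^2\leq\rho\leq Cd^2$ and, where $s>0$,
\begin{equation*}
|\nabla s|\leq C,\qquad -C|v|^2\leq\nabla^2s(v,v)\leq C\Big(|v|^2+\frac{N(v)}{s}\Big).
\end{equation*}
At each point off $X$ there is a complex line on which $\ddbar\sqrt\rho\leq C\omega$.
\end{lemma}

\begin{proof}
In a chart, the inverse function theorem gives $z=p+w$ with $p\in X$, $w\in\sqrt{-1}T_pX$ and $|w|$ comparable to $d(z)$. The form $q=D^2\rho(p)$ is nonnegative. Its kernel contains $T_pX$ and no complex line, so it equals $T_pX$. At $z$,
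\begin{equation*}
\rho=\tfrac12q(w,w)+O(|w|^3),\quad D\rho=q(w,\cdot)+O(|w|^2),\quad D^2\rho=q+O(|w|).
\end{equation*}
This gives the bounds for $\rho$ and $\nabla s$. Since $4s^3D^2s=2s^2D^2\rho-D\rho\otimes D\rho$,
\begin{equation*}
4s^3D^2s(v,v)=q(w,w)q(v,v)-q(w,v)^2+2\delta^2q(v,v)+O(s^3|v|^2).
\end{equation*}
The main term is nonnegative by the Cauchy-Schwarz inequality. It is at most $Cs^2q(v,v)\leq Cs^2(N(v)+s|v|^2)$. When $\delta=0$, it vanishes for $v=w$ and for $v=\sqrt{-1}w$.
\end{proof}

Define
\begin{equation*}
\ov u=\frac{5\sqrt\rho}{4\ve}-\frac{\rho}{4\ve^2}.
\end{equation*}
Then $0\leq\ov u\leq1$ on $\ov M$, with $\ov u=1$ on $\de M$.

\begin{lemma}\label{upper}
Let $\ve$ be small and $0\leq\kappa\leq\frac13$. If $w\in\mathrm{USC}(\ov M)\cap\mathrm{PSH}(M,\chi)$ satisfies $w\leq\kappa$ on $X$ and $w\leq1$ on $\de M$, then $w\leq\kappa+(1-\kappa)\ov u$.
\end{lemma}

\begin{proof}
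Otherwise the difference has a positive maximum in $M\setminus X$, where $\chi+(1-\kappa)\ddbar\ov u\geq0$. On the line given by Lemma \ref{geometry}, this form is at most $(C+C\ve^{-1}-\frac16\ve^{-2})\omega<0$.
\end{proof}

We use the following existence theorem \cite[Theorem 1.1]{GL}. On a compact Hermitian manifold with smooth boundary, let $f(z,t)$ be smooth and positive. If there is a smooth $\underline u$ with $\chi_{\underline u}>0$ and $\chi_{\underline u}^n\geq f(z,\underline u)\omega^n$, then $\chi_u^n=f(z,u)\omega^n$ has a smooth solution with $\chi_u>0$ and the same boundary values.

For small $\delta>0$, choose a smooth function $h\geq2s/\ve$ on $\ov M$ with $\|h-2s/\ve\|_{C^2}\leq\delta$. For $\beta\geq1/\delta$ consider
\begin{equation}\label{approx}
\chi_{u_\delta}^n=e^{\beta(u_\delta-h)}\omega^n,\quad \chi_{u_\delta}>0,\quad u_\delta=1\text{ on }\de M.
\end{equation}
Since $\rho/\ve^2<h$, any smooth function which equals $\rho/\ve^2$ near $\de M$ and is $C^2$ close to it is a subsolution. So (\ref{approx}) has a smooth solution. At a positive maximum of $u_\delta-h$ we have $e^{\beta(u_\delta-h)}\omega^n\leq\chi_h^n$. Hence we can fix $\beta=\beta(\delta)\geq1/\delta$ such that $u_\delta\leq h+\delta$.

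\begin{proposition}\label{zero}
Let $\kappa=2\delta/\ve+2\delta\leq\frac13$. Then
\begin{equation}\label{sandwich}
\rho/\ve^2\leq u_\delta\leq\kappa+(1-\kappa)\ov u,
\end{equation}
and $u_\delta\to u$ uniformly as $\delta\to0$.
\end{proposition}

\begin{proof}
On $X$ we have $u_\delta\leq\kappa$, so the upper bound follows from Lemma \ref{upper}. Also $u_\delta-\kappa$ is a competitor in (\ref{envelope}), so $u_\delta\leq u+\kappa$.

Let $w$ be any competitor. Then $w\leq\ov u\leq h$. For $0<t\leq1$ put
\begin{equation*}
w_t=(1-t)w+t\rho/\ve^2+\tfrac n\beta\log t .
\end{equation*}
If $w_t-u_\delta$ had a positive maximum, it would be interior, and $\chi_{u_\delta}\geq t\omega$ there. By (\ref{approx}), $u_\delta\geq h+\frac n\beta\log t\geq w_t$ at that point, which is absurd. Thus $w_t\leq u_\delta$. Taking $t=1$ gives the lower bound in (\ref{sandwich}). Taking the supremum over $w$ and $t=1/\beta$ gives the convergence.
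\end{proof}

Until the end of Section 4 we write $u$ for $u_\delta$. Let $\ti g$ be the metric of $\chi_u$, and put
\begin{equation*}
L=\ti g^{i\ov j}\de_i\de_{\ov j},\qquad \F=\ti g^{i\ov j}g_{i\ov j}.
\end{equation*}
Note that $L\rho\geq\F$.

\begin{lemma}\label{differentiate}
Let $\xi(z)=v+E(z-z_0)$ in a chart, where $E$ is complex linear. At $z_0$,
\begin{align}
\big|L(Du(\xi))-\beta D(u-h)(v)\big|&\leq C(|v|+|E|)(1+\F),\label{once}\\
L(D^2u(\xi,\xi))-\beta D^2(u-h)(v,v)&\geq-C(|v|+|E|)^2(1+\F).\label{twice}
\end{align}
\end{lemma}

\begin{proof}
For real $t$, the map $\Phi_t(z)=z+t\xi(z)$ is holomorphic. The matrix $A_t$ of $\Phi_t^*\chi+\ddbar(u\circ\Phi_t)$ at $z_0$ therefore satisfies
\begin{equation*}
\log\det A_t=\big(\beta(u-h)+\log\det g\big)(z_0+tv)+\log|\det(I+tE)|^2 .
\end{equation*}
Differentiate once and twice at $t=0$, and use $(\log\det A_t)''\leq\operatorname{tr}(A_t^{-1}A_t'')$. The $k$th derivative of $\Phi_t^*\chi$ at $z_0$ is $O((|v|+|E|)^k)$.
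\end{proof}

\section{First order estimate}
\begin{proposition}\label{first}
We have $|\nabla u|\leq C_\ve$ on $\ov M$.
\end{proposition}

\begin{proof}
On $\de M$ we have $du=b\,d\rho$ for a function $b$, and (\ref{sandwich}) gives
\begin{equation}\label{slope}
\tfrac14\ve^{-2}\leq b\leq\ve^{-2}.
\end{equation}
Let $\lambda$ be the maximum of $du(v)/(1-K\rho)$ over all unit vectors $v$. By (\ref{slope}), we may assume that it is attained at an interior point $z_0$. Use normal holomorphic coordinates at $z_0$ and the constant field $\xi=v$. Then $d|\xi|_g=0$ at $z_0$, so for large $K$,
\begin{equation*}
L(Du(\xi))\leq\lambda L\big((1-K\rho)|\xi|_g\big)\leq\lambda(C-K)\F\leq-\lambda\F .
\end{equation*}
Since $1-K\rho\geq\frac12$ and $|\nabla h|\leq C_\ve$, (\ref{once}) gives
\begin{equation*}
L(Du(\xi))\geq\beta(\lambda/2-C_\ve)-C(1+\F).
\end{equation*}
As $\beta\geq1$, these inequalities force $\lambda\leq C_\ve$.
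\end{proof}

\section{Second order estimate}
\begin{proposition}\label{second}
For every tangent vector $v$ on $\ov M$,
\begin{equation*}
\nabla^2u(v,v)\leq C_\ve\Big(|v|^2+\frac{N(v)}{s}\Big).
\end{equation*}
\end{proposition}

\subsection{Boundary estimate}
We use the barrier argument of \cite{CKNS,Gu}, and check that it is uniform in $\beta$.

\begin{lemma}\label{boundary}
We have $|\nabla^2u|\leq C_\ve$ on $\de M$.
\end{lemma}

\begin{proof}
Take coordinates centered at a boundary point in which $d\rho(0)$ is a multiple of $dx_n$. The pure tangential second derivatives of $u$ at $0$ are $b$ times those of $\rho$, so they are bounded.

We work in $\Omega=M\cap\{|z|<r\}$, with $r=r(\ve)$ small. There $u\leq1$ and $h\geq\frac32$. Hence $\F\geq ne^{\beta/2n}\geq\beta/2$, and (\ref{once}) shows that $|Lu_\gamma|\leq C_\ve\F$ for every real coordinate derivative $u_\gamma$. For a tangential index $\gamma$ let $T=\de_\gamma-(\rho_\gamma/\rho_{x_n})\de_{x_n}$. We have
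\begin{equation*}
u_{x_n\ov j}=2u_{n\ov j}+\sqrt{-1}u_{y_n\ov j},\qquad \ti g^{i\ov j}u_{n\ov j}=\delta^i_n-\ti g^{i\ov j}\chi_{n\ov j}.
\end{equation*}
It follows that $|L(Tu)|\leq C_\ve\F+\ti g^{i\ov j}u_{y_ni}u_{y_n\ov j}$, and so
\begin{equation*}
L(\pm Tu+u_{y_n}^2)\geq-C_\ve\F .
\end{equation*}
On $\de M$ we have $Tu=0$ and $|u_{y_n}|\leq C_\ve|z|$. For $C_2\gg C_1\gg1$ depending on $\ve$, the function
\begin{equation*}
\pm Tu+u_{y_n}^2-C_1|z|^2+C_2(\rho-\ve^2)
\end{equation*}
is thus $L$-subharmonic in $\Omega$, nonpositive on $\de\Omega$, and zero at $0$. This gives $|u_{\gamma x_n}(0)|\leq C_\ve$.

On the complex tangent space at $0$, (\ref{slope}) gives $\chi_u=\chi+b\ddbar\rho\geq\omega$ for small $\ve$. All entries of $\ti g$ other than $\ti g_{n\ov n}$ are bounded, and $\chi_u^n\leq\omega^n$. Hence $0<\ti g_{n\ov n}(0)\leq C_\ve$, which bounds $u_{x_nx_n}(0)$.
\end{proof}

\subsection{Auxiliary function}
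Put
\begin{equation*}
\tau=s+K\rho,\qquad B(z,v)=(1-K\rho)|v|_g^2+\frac{N(v)}{\tau}.
\end{equation*}
By Lemma \ref{geometry} and $K\ve\leq1$,
\begin{equation}\label{tau}
s\leq\tau\leq2s,\qquad |\nabla\tau|+|\nabla(K\rho)|\leq C,\qquad L\tau\geq(K-C)\F,
\end{equation}
where $C$ is independent of $K$. In particular, $B$ is comparable to $|v|^2+N(v)/s$.

\begin{lemma}\label{barrier}
Let $K$ be large. Given $z_0\in M$ and a vector $v$ at $z_0$, put $e=\theta(v)/\tau\in\R^n$. In normal coordinates at $z_0$ there is a complex linear $E$, with $|E|\leq C(|v|+|e|)$, such that $\xi=v+E(z-z_0)$ satisfies
\begin{equation*}
L\big(B(z,\xi(z))\big)\leq-(|v|^2+|e|^2)\F\quad\text{at }z_0 .
\end{equation*}
\end{lemma}

\begin{proof}
Consider the map $E\mapsto\theta\circ E$ from $\operatorname{End}_\C(\C^n)$ to $\operatorname{Hom}_\R(\C^n,\R^n)$. It is injective because $\ker\theta$ contains no complex line. Both spaces have real dimension $2n^2$, so it is invertible, and by compactness its inverse is uniformly bounded. We can therefore solve
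\begin{equation*}
\theta(Ew)=e\,d\tau(w)-(D_w\theta)(v)\quad\text{for all }w\in\C^n,
\end{equation*}
with $|E|\leq C(|v|+|e|)$. This equation says that $\theta(\xi)/\tau$ has zero differential at $z_0$. With $e$ held constant,
\begin{equation*}
\frac{N(\xi)}{\tau}=2e\cdot\theta(\xi)-|e|^2\tau+\tau\Big|\frac{\theta(\xi)}{\tau}-e\Big|^2,
\end{equation*}
and the second derivatives of the last term vanish at $z_0$. By (\ref{tau}),
\begin{equation*}
L\Big(\frac{N(\xi)}\tau\Big)\leq C|e|(|v|+|E|)\F-(K-C)|e|^2\F
\end{equation*}
and
\begin{equation*}
L\big((1-K\rho)|\xi|_g^2\big)\leq-K|v|^2\F+C(|v|+|E|)^2\F .
\end{equation*}
The sum is at most $-(K-C)(|v|^2+|e|^2)\F$.
\end{proof}

\subsection{Proof of Proposition \ref{second}}
Let
\begin{equation*}
W(z,v)=\nabla^2u(v,v)+|\nabla u|^2|v|^2,\qquad \lambda=\max_{z\in\ov M,\ v\neq0}\frac{W(z,v)}{B(z,v)}.
\end{equation*}
It suffices to show that $\lambda\leq C_\ve$. By Proposition \ref{first} and Lemma \ref{boundary}, we may assume that $\lambda>0$ and that it is attained at $(z_0,v)$ with $z_0\in M$. Take normal coordinates and $\xi$ as in Lemma \ref{barrier}. The function $W(z,\xi)-\lambda B(z,\xi)$ has a maximum at $z_0$, so at this point
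\begin{equation}\label{max}
L(W(z,\xi))\leq-\lambda(|v|^2+|e|^2)\F .
\end{equation}

For a lower bound, let $S^2=\sum_\gamma\ti g^{i\ov j}u_{\gamma i}u_{\gamma\ov j}$, where $\gamma$ runs over the real coordinates. We have $\nabla^2u(\xi,\xi)=D^2u(\xi,\xi)-Du(Y)$ with $Y=\Gamma(\xi,\xi)$, where $\Gamma$ denotes the Christoffel symbols. Since $\Gamma(z_0)=0$, at $z_0$ we have $Y=0$, $|DY|\leq C|v|^2$ and $|D^2Y|\leq C|v|(|v|+|E|)$. Hence
\begin{equation}\label{Christoffel}
|L(Du(Y))|\leq C|v|^2S\sqrt\F+C_\ve(|v|+|E|)^2\F .
\end{equation}
Applying (\ref{once}) to the coordinate fields gives $L|\nabla u|^2\geq2S^2-C_\ve(\beta+\F)$. Therefore
\begin{equation}\label{gradient}
\begin{split}
L(|\nabla u|^2|\xi|_g^2)\geq{}&2S^2|v|^2-C_\ve S\sqrt\F\,|v||E|\\
&-C_\ve\beta|v|^2-C_\ve(|v|+|E|)^2\F .
\end{split}
\end{equation}
We combine (\ref{twice}), (\ref{Christoffel}) and (\ref{gradient}), and absorb the terms linear in $S$ into $2S^2|v|^2$. This gives
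\begin{equation*}
L(W(z,\xi))\geq\beta\big(\nabla^2(u-h)(v,v)-C_\ve|v|^2\big)-C_\ve(|v|^2+|e|^2)(1+\F).
\end{equation*}
At $(z_0,v)$ we have $\nabla^2u(v,v)\geq(\lambda-C_\ve)B$. Lemma \ref{geometry} gives $\nabla^2h(v,v)\leq C_\ve B$. Since $\tau\geq\delta\geq1/\beta$, we also have $|v|^2+|e|^2\leq3\beta B$. Thus
\begin{equation*}
L(W(z,\xi))\geq\beta(\lambda-C_\ve)B-C_\ve(|v|^2+|e|^2)\F .
\end{equation*}
If $\lambda>C_\ve$, this contradicts (\ref{max}). \qed

\section{Proof of Theorem \ref{tube}}
We now write $u$ for the envelope again. Since $\chi_{u_\delta}>0$, the Laplacian of $u_\delta$ is bounded below. Propositions \ref{first} and \ref{second} therefore give
\begin{equation*}
|\nabla u_\delta|+s\,|\nabla^2u_\delta|\leq C_\ve .
\end{equation*}
By Proposition \ref{zero}, $u$ is $\chi$-plurisubharmonic, satisfies $\rho/\ve^2\leq u\leq\ov u$, and obeys the asserted estimate. Off $X$ we have $u_\delta-h\leq\kappa-\frac{3}{4\ve}\sqrt\rho$, so $\chi_{u_\delta}^n\to0$ locally uniformly there. The Monge-Amp\`ere operator is continuous under uniform convergence \cite{BT76}, so $u$ solves (\ref{HCMA}).

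Finally, $0\leq u\leq C_\ve d$. Hence $u^2$ is $C^1$, its gradient vanishes on $X$, and
\begin{equation*}
\nabla^2(u^2)=2\,du\otimes du+2u\nabla^2u
\end{equation*}
is bounded off $X$. It follows that $u^2\in C^{1,1}(\ov M)$. \qed

\section{Proofs of Theorems \ref{potential} and \ref{density}}
This section is independent of Sections 2--5. We use the following standard facts (\cite[Appendix B]{ST}, \cite{Si}). The function $V$ is continuous and lies in $\mathcal{L}$. The set $\Lambda$ is compact, and $\mu_Q$ is a probability measure supported in $\Lambda$. If $w\in\mathcal{L}$ and $w\leq Q$ on $\Lambda$, then $w\leq V$. Clearly $V(\ov z)=V(z)$.

Fix $R$ with $\Lambda\subset\{|x|\leq R-1\}$. Positive constants $c,C$ depend on $Q$, $\alpha$ and $R$. Put $U(z)=V(z)-Q(\Rea z)$. Then $U\leq0$ on $\R^n$, with equality exactly on $\Lambda$.

\subsection{Representing measures}
The next lemma is a form of Edwards' duality \cite{Ed}. A related dual formula on $\C^n$ appears in \cite{Na}. What we need in addition is the circle variable $\zeta$.

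\begin{lemma}\label{measure}
For each $z\in\C^n$ there are $\tau\geq0$ and a probability measure $\nu$ on $\{|\zeta|=1\}\times\Lambda$ such that, with $t=e^{-\tau}$,
\begin{equation}\label{Jensen}
W(t,tz)\leq\int W(\zeta,\zeta x)\,d\nu
\end{equation}
for all plurisubharmonic $W$ on $\C^{n+1}$, and
\begin{equation}\label{value}
V(z)=\tau+\int Q(x)\,d\nu .
\end{equation}
\end{lemma}

\begin{proof}
For a continuous function $f$ on $\{|\zeta|=1\}\times\Lambda$ and $0<t\leq1$, let $\phi_t(f)$ be the supremum of $W(t,tz)$ over continuous plurisubharmonic $W$ on $\C^{n+1}$ with $W(\zeta,\zeta x)\leq f(\zeta,x)$. We claim that
\begin{equation}\label{claim}
\phi_t(Q)-\log t\leq V(z)\quad\text{for some }t\in(0,1].
\end{equation}

Suppose not. The constant $\min_\Lambda Q$ is a competitor, and it gives a value greater than $V(z)+1$ for all small $t$. By compactness, a maximum $W$ of finitely many competitors satisfies
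\begin{equation*}
\inf_{0<t\leq1}\big(W(t,tz)-\log t\big)>V(z).
\end{equation*}
Replacing $W(Z)$ by $\max_{|\zeta|=1}W(\zeta Z)$, we may assume that $W$ is invariant under the circle action. By Kiselman's minimum principle \cite{Ki},
\begin{equation*}
w(z')=\inf_{0<|\zeta|<1}\big(W(\zeta,\zeta z')-\log|\zeta|\big)
\end{equation*}
is plurisubharmonic. Taking $\zeta=1/|z'|$ shows that $w\in\mathcal{L}$, and letting $\zeta\to1$ shows that $w\leq Q$ on $\Lambda$. Hence $w(z)\leq V(z)$, a contradiction.

For $t$ as in (\ref{claim}), $\phi_t$ is finite on all continuous functions. It is superadditive and positively homogeneous, and $\phi_t(f)\geq\min f$. The Hahn-Banach theorem gives a linear functional $\nu\geq\phi_t$ with $\nu(Q)=\phi_t(Q)$. It is a probability measure satisfying (\ref{Jensen}) for continuous $W$, and hence for all $W$ by regularization. By (\ref{claim}), $V(z)\geq\tau+\int Q\,d\nu$. The opposite inequality is (\ref{Jensen}) for the plurisubharmonic extension of $V(Z/Z_0)+\log|Z_0|$ to $\C^{n+1}$.
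\end{proof}

Put $\sigma=\sinh\tau$. For $w\in\mathcal{L}$, let $\ti w(Z_0,Z)$ be the plurisubharmonic extension of $w(Z/Z_0)+\log|Z_0|$. Given $a,e\in\R^n$, apply (\ref{Jensen}) to
\begin{equation*}
W(Z_0,Z)=\ti w\Big(Z_0,\ Z+Z_0a+\tfrac{\sqrt{-1}}{2}(1-Z_0^2)e\Big).
\end{equation*}
Since $\frac{\sqrt{-1}}2(\zeta^{-1}-\zeta)=\Ima\zeta$ on the unit circle, we obtain
\begin{equation}\label{shear}
w(z+a+\sqrt{-1}\sigma e)\leq\tau+\int w(x+a+e\Ima\zeta)\,d\nu .
\end{equation}

From now on $z=x_0+\sqrt{-1}y_0$ and $|z|\leq R$. By (\ref{value}), $\tau\leq C$, so $\tau\leq\sigma\leq C\tau$.

\begin{lemma}\label{moments}
We have $\int\Ima\zeta\,d\nu=0$ and
\begin{equation*}
\dist(z,\Lambda)+\Big|\int(x-x_0)\,d\nu\Big|+\int\big(|x-x_0|^{1+\alpha}+|\Ima\zeta|^{1+\alpha}\big)\,d\nu\leq C\sigma .
\end{equation*}
\end{lemma}

\begin{proof}
Testing (\ref{Jensen}) with harmonic polynomials in $Z_0$ shows that the $\zeta$-marginal of $\nu$ is the harmonic measure of the disc at $t$. If $\tau>0$, its density at $e^{\sqrt{-1}\vartheta}$, $|\vartheta|\leq\pi$, is even in $\vartheta$ and at most $C\tau/\vartheta^2$. If $\tau=0$, it is the point mass at $1$. This proves the assertions on $\zeta$.

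Let $w$ be continuous and plurisubharmonic, with $|w|\leq C$ on the ball of radius $2R$. Gluing with $C_1\log(|\cdot|/R)-C$ by a maximum, we get an element of $C_1\mathcal{L}$ equal to $w$ on the ball of radius $R$. So (\ref{shear}) with $a=e=0$ gives
\begin{equation}\label{anypsh}
w(z)\leq\int w(x)\,d\nu+C\tau .
\end{equation}
Linear functions $w$ give the bound on $\int(x-x_0)\,d\nu$.

For $0<\gamma<1$, the principal branch of $\Rea\eta^\gamma$ extends to a continuous subharmonic function of $\eta\in\C$. It equals $|\eta|^\gamma\cos\pi\gamma$ on the negative axis. We apply (\ref{anypsh}) to
\begin{equation*}
w(z')=\Rea\Big(r^2-\sum_j(z'_j-x_{0,j})^2\Big)^\gamma,\qquad w(z)=(r^2+|y_0|^2)^\gamma .
\end{equation*}
For $r=\dist(x_0,\Lambda)$ and $\gamma=\frac12$, $w$ vanishes on $\Lambda$ and $w(z)=\dist(z,\Lambda)$. For $r=0$ and $\gamma=\frac{1+\alpha}2$, we have $w=-c|x-x_0|^{1+\alpha}$ on $\R^n$ and $w(z)\geq0$. These two choices give the remaining bounds.
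\end{proof}

In particular, $\sigma>0$ if $z\notin\Lambda$. The following proposition is the key estimate.

\begin{proposition}\label{key}
There are $\ell,p_0\in\R^n$ with $|\ell|+|p_0|\leq C$ such that, for all $a,e\in\R^n$ with $|a|\leq2R$ and $|e|\leq1$,
\begin{align}
V(z+a+\sqrt{-1}\sigma e)&\leq V(z)+\ell\cdot a+\sigma p_0\cdot e+C(|a|^2+\sigma|e|^2),\label{K1}\\
U(z+a+\sqrt{-1}\sigma e)&\leq U(z)+\sigma\big(p_0\cdot e+C|a|+C|e|^2\big).\label{K2}
\end{align}
\end{proposition}

\begin{proof}
Apply (\ref{shear}) to $V$, and use $V\leq Q$ on $\R^n$ and (\ref{value}). We get
\begin{equation}\label{compare}
V(z+a+\sqrt{-1}\sigma e)-V(z)\leq\int\big(Q(x+a+e\Ima\zeta)-Q(x)\big)\,d\nu .
\end{equation}
For a $C^{1,\alpha}$ function $f$ on $\{|x|\leq R\}$, Taylor expansion at $x_0$, Young's inequality and Lemma \ref{moments} give
\begin{equation}\label{test}
\Big|\int f\,d\nu-f(x_0)\Big|+\Big|\int\nabla f\,\Ima\zeta\,d\nu\Big|\leq C\sigma\|f\|_{C^{1,\alpha}} .
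\end{equation}
Let $\ell=\int\nabla Q\,d\nu$ and $p_0=\sigma^{-1}\int\nabla Q\,\Ima\zeta\,d\nu$, with $p_0=0$ if $\sigma=0$. Both are bounded. Since $\int(\Ima\zeta)^2d\nu\leq C\sigma$, expanding (\ref{compare}) to second order gives (\ref{K1}).

Next put $Q_a=Q(\cdot+a)-Q$, so that $\|Q_a\|_{C^{1,\alpha}}\leq C|a|$. The integrand in (\ref{compare}) is at most
\begin{equation*}
Q_a(x)+\big(\nabla Q(x)+\nabla Q_a(x)\big)\cdot e\Ima\zeta+C|e|^2(\Ima\zeta)^2 .
\end{equation*}
Subtracting $Q_a(x_0)$ and applying (\ref{test}) to $Q_a$, we obtain (\ref{K2}).
\end{proof}

\subsection{Proof of Theorem \ref{potential}}
We have $\sigma\geq c\dist(z,\Lambda)$. So (\ref{K1}) shows that $V$ is locally semiconcave off $\Lambda$. Since $V$ is subharmonic, it is locally $C^{1,1}$ there. Moreover $\nabla V(z)=(\ell,p_0)$, and $|D^2V(z)|\leq C/\sigma$ at points of twice differentiability. This is the asserted Hessian bound. As $V$ is continuous and has bounded gradient off $\R^n$, it is Lipschitz on the ball of radius $R$.

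Let $G=\nabla_xU$ off $\Lambda$ and $G=0$ on $\Lambda$. By (\ref{K2}), $|G(z)|\leq C\sigma$. Hence
\begin{equation}\label{product}
|G|\,|DG|\leq C\quad\text{almost everywhere off }\Lambda .
\end{equation}

We check that $G$ is continuous at $x_*\in\Lambda$. Let $z_k\to x_*$ with $z_k\notin\Lambda$. After passing to a subsequence, $\sigma_k\to\sigma_*$ and $G(z_k)\to G_*$. If $\sigma_*=0$, then $G_*=0$. If $\sigma_*>0$, passing to the limit in (\ref{K1}) gives a real linear function $l$, whose $x$-gradient is $\nabla Q(x_*)+G_*$, such that
\begin{equation*}
w(z'):=V(x_*+z')-V(x_*)-l(z')\leq C'|z'|^2
\end{equation*}
near $0$. Since $w$ is subharmonic and $w(0)=0$, the mean of $|w|$ over $\{|z'|<r\}$ is $O(r^2)$. Since $w$ is also Lipschitz, $w=o(|z'|)$. Thus $U$ is differentiable at $x_*$, with $x$-gradient $G_*$. But $U|_{\R^n}$ has a maximum at $x_*$, so again $G_*=0$.

The map $|G|G$ is therefore continuous and vanishes on $\Lambda$. By (\ref{product}) it is Lipschitz on the ball, which implies that $G\in C^{0,1/2}$. Finally, the identity
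\begin{equation*}
U(z+a)-U(z)=\int_0^1G(z+ra)\cdot a\,dr\qquad(a\in\R^n)
\end{equation*}
holds for $z\notin\R^n$, and so everywhere by continuity. Hence $\nabla_xV=\nabla Q+G$. \qed

\subsection{Proof of Theorem \ref{density}}
By (\ref{K1}) with $e=0$, $V$ is uniformly semiconcave in $x$ on any ball. Plurisubharmonicity says that $\de_{x}^2V(v,v)+\de_y^2V(v,v)\geq0$ for all $v\in\R^n$, in the sense of distributions. So on any ball $V+C|y|^2$ is convex in $y$, for a suitable $C$. Let $P_x$ be the subdifferential of $y\mapsto V(x+\sqrt{-1}y)$ at $y=0$. It is a nonempty compact convex set, with support function
\begin{equation*}
F(x,y)=\lim_{r\to0^+}\frac{V(x+\sqrt{-1}ry)-V(x)}{r}.
\end{equation*}
The sets $P_x$ are uniformly bounded. Since $V$ is even in $y$, we have $P_x=-P_x$, and $P_x=\{0\}$ for $x\notin\Lambda$.

\subsection*{Step 1. The density}
Fix $x_0\in\R^n$. By Theorem \ref{potential}, as $r\to0$,
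\begin{equation*}
r^{-1}\big(V(x_0+rz)-V(x_0)\big)\longrightarrow\nabla_xV(x_0)\cdot x+F(x_0,y)
\end{equation*}
locally uniformly. For a convex function $f(y)$, the measure $(\frac1\pi\ddbar f)^n$ is $\frac{n!}{(2\pi)^n}dx$ times the real Monge-Amp\`ere measure of $f$. For $f=F(x_0,\cdot)$, the latter is $\operatorname{Vol}(P_{x_0})\delta_0$. By the continuity theorem of \cite{BT76}, the measures $r^{-n}\mu_Q(x_0+r\,\cdot)$ converge weakly to $\psi(x_0)\,dx$, where
\begin{equation}\label{psi}
\psi(x)=\frac{n!}{(2\pi)^n}\operatorname{Vol}(P_x).
\end{equation}
So $\mu_Q$ has the finite density $\psi(x_0)$ at every point $x_0$. It follows that $\mu_Q=\psi\,dx$.

\subsection*{Step 2. The Hamiltonian}
Let $\mathcal{P}=\{(x,p)\ |\ x\in\Lambda,\ p\in P_x\}$. Take $z=x_0+\sqrt{-1}y_0\notin\Lambda$ with $|z|\leq R$, so that $p_0=\nabla_yV(z)$. Take also $(x,p)\in\mathcal{P}$ and $|e|\leq1$. Semiconvexity in $y$ and $U(x)=0$ give
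\begin{gather*}
U\big(x+\sqrt{-1}(y_0+\sigma e)\big)\geq p\cdot(y_0+\sigma e)-C|y_0|^2-C\sigma^2|e|^2,\\
U(z)\leq U(x_0)+p_0\cdot y_0+C|y_0|^2 .
\end{gather*}
We insert these into (\ref{K2}) with $a=x-x_0$ and divide by $\sigma$. Since $|y_0|\leq C\sigma$ and $\sigma\leq C$, we get
\begin{equation*}
(p-p_0)\cdot\Big(\frac{y_0}\sigma+e\Big)-C|e|^2\leq\frac{U(x_0)}\sigma+C|x-x_0|+C|y_0| .
\end{equation*}
Choosing for $e$ a small fixed multiple of $p-p_0$, we obtain
\begin{equation}\label{well}
\frac{y_0}\sigma\cdot(p-p_0)+c|p-p_0|^2\leq\frac{U(x_0)}\sigma+C|x-x_0|+C|y_0|\quad\text{on }\mathcal{P}.
\end{equation}

For a large constant $A$, let $H$ be the supremum of all functions
\begin{equation*}
f(x,p)=|p-m|^2-A|x-x_0|-k\qquad(|m|\leq A,\ x_0\in\R^n,\ k\in\R)
\end{equation*}
which are nonpositive on $\mathcal{P}$. Since $\mathcal{P}$ is nonempty and symmetric in $p$, $H$ is finite and $A$-Lipschitz in $x$, and $H-|p|^2$ is even and convex in $p$. We claim that
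\begin{equation}\label{sublevel}
\{H\leq0\}=\mathcal{P}.
\end{equation}
Given $(x_0,p')\notin\mathcal{P}$, we must find such an $f$ with $f(x_0,p')>0$. There are three cases.

If $|x_0|>R$, take $f=|p|^2-A|x-x_0|+1$.

If $|x_0|\leq R$ and $x_0\notin\Lambda$, apply (\ref{well}) with $y_0=0$. Then $p_0=0$ and $U(x_0)<0$, so we can take $f=|p|^2-A|x-x_0|-U(x_0)/(c\sigma)$.

If $x_0\in\Lambda$, then $p'\notin P_{x_0}$. Choose a unit vector $\xi$ with $p'\cdot\xi>F(x_0,\xi)$. Apply (\ref{well}) with $y_0=r\xi$ and let $r\to0^+$. Along a subsequence, $y_0/\sigma\to\kappa\xi$ with $0\leq\kappa\leq C$, and $p_0\to p_*$. By semiconvexity, $p_*\cdot\xi=F(x_0,\xi)$. Hence
\begin{equation*}
f=\frac\kappa c\,\xi\cdot(p-p_*)+|p-p_*|^2-A|x-x_0|
\end{equation*}
has the required form, is nonpositive on $\mathcal{P}$, and is positive at $(x_0,p')$.

This proves (\ref{sublevel}). Together with (\ref{psi}) it gives (\ref{Weyl}).

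\subsection*{Step 3. The Lipschitz estimate}
For a unit vector $\xi$, let $r(x,\xi)=\max\{r\geq0\ |\ r\xi\in P_x\}$. Suppose that $r=r(x,\xi)>0$, so that $(x,r\xi)\in\mathcal{P}$. The function $b\mapsto H(x,b\xi)-b^2$ is even and convex, hence nondecreasing for $b\geq0$. For $0\leq b\leq r$ and any $x'$ it follows that
\begin{equation*}
H(x',b\xi)\leq b^2-r^2+A|x-x'| .
\end{equation*}
By (\ref{sublevel}), $r(x',\xi)^2\geq r(x,\xi)^2-A|x-x'|$. This also holds trivially when $r(x,\xi)=0$. So $r(\cdot,\xi)^2$ is $A$-Lipschitz.

If $n=1$, $\psi^2$ is a constant multiple of $r(\cdot,1)^2$. If $n\geq2$, polar coordinates show that $\psi(x)^{2/n}$ is a constant multiple of the norm of $r(x,\cdot)^2$ in $L^{n/2}(S^{n-1})$. In both cases $\psi^{2/n}$ is Lipschitz. \qed

\subsection{Sharpness}\label{Gauss}
Let $Q=|x|^2$. For $\tau>0$ consider the ellipse
\begin{equation*}
f(\zeta)=\frac{\zeta^{-1}+\zeta}{2\cosh\tau}\,x+\sqrt{-1}\,\frac{\zeta^{-1}-\zeta}{2\sinh\tau}\,y .
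\end{equation*}
It maps the unit circle into $\R^n$ and $e^{-\tau}$ to $z$. The function $V\circ f+\log|\zeta|$ is subharmonic in the disc, so the Poisson formula gives
\begin{equation*}
U(z)\leq\tau-|x|^2\tanh\tau+|y|^2(\coth\tau-1).
\end{equation*}
Optimizing in $\tau$, we find that $U(x)\leq-c(|x|-1)^{3/2}$ for $1<|x|<2$, that $\Lambda\subset\{|x|\leq1\}$, and that $P_x\subset\{|p|^2\leq4(1-|x|^2)\}$ for $|x|<1$. The ellipsoid $\{4|x|^2+|p|^2\leq4\}$ has volume $(2\pi)^n/n!$. Since $\mu_Q$ has mass one, (\ref{psi}) forces
\begin{equation*}
\psi=c_n(1-|x|^2)_+^{n/2},\qquad\Lambda=\{|x|\leq1\}.
\end{equation*}
Thus $\psi^\gamma$ is not Lipschitz for any $0<\gamma<2/n$, and $V|_{\R^n}$ is not locally $C^{1,\gamma}$ for any $\gamma>1/2$.

\end{document}
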